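\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\title{\large BRAGG GLASS AND SUPER-ROUGH FLUCTUATIONS\\ IN THE RANDOM FIELD XY MODEL WITHOUT VORTICES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The random field XY model without vortices is the standard model of a periodic elastic medium pinned by impurities. We determine the fluctuations of its ground state $\varphi$ when the field term has the Villain form. In dimension three we show, for every strength of the field, that $\E(\varphi_x-\varphi_0)^2$ is of order $\log|x|$ and that the structure factor is of order $|k|^{-3}$. This is the roughness predicted for the Bragg glass. In dimension four the variance grows like an iterated logarithm. In dimension two and for infinite field strength we compute the covariance exactly and obtain the predicted super-roughness, $\E(\varphi_x-\varphi_0)^2\sim(8\pi^2)^{-1}\log^2|x|$. All results follow from a formula, valid on every finite weighted graph, that expresses the covariance of the ground state through branch points of the uniform spanning tree.
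\end{abstract}

\section{Introduction}

The effect of a random external field on the fluctuations of a spin system is best understood in mean-field models. For the random field Curie-Weiss model there are limit theorems for the magnetization \cite{AP}, a large deviations principle \cite{LMT} and, by the work of L\"owe and Meiners \cite{LM}, moderate deviations principles on the scales in between. At a second-order transition the magnetization of $n$ spins fluctuates on the scale $n^{5/6}$ instead of $n^{3/4}$. The size of the fluctuations is thus set by the disorder and not by the temperature. Mean-field models stand in for short-range models, and one would like to know the size of such disorder-induced fluctuations on $\Z^d$.

\noindent Imry and Ma \cite{IM} predicted when a weak random field destroys long-range order. For Ising spins this happens exactly if $d\le2$ \cite{AW,BK,DZ}. For continuous spins there is no magnetization if $d\le4$ \cite{AW,DHP}, and the question becomes how strongly the spins fluctuate. It is usually asked for the XY model without vortices, which also describes charge density waves and flux line lattices in impure samples. Perturbation theory suggests that the variance of the angle between two spins at distance $r$ grows like $r^{4-d}$. Renormalization group and replica computations predict something quite different, with zero temperature governing the glassy phase:
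\begin{itemize}
\item For $d=3$ the variance grows like $\log r$ \cite{Nat,Kor,GL}. This almost ordered state is called the Bragg glass.
\item For $d=2$ it grows like $\log^2r$ \cite{CO,TD}, a behavior known as super-roughness. For ground states this has been seen in simulations \cite{ZMS,RB}.
\item For $d=4$ it grows like $\log\log r$ \cite{CGL}.
\end{itemize}
The rigorous results are far from these laws. For a general class of random potentials, Dembin, Elboim, Hadas and Peled \cite{DEHP} bound the height of the ground state in a box of side $L$ by $L^{(4-d)/4}$ if $d\le3$ and by a constant if $d\ge5$. Garban and Sep\'ulveda \cite{GS} prove a logarithmic lower bound for $d=2$ at high temperature. To our knowledge, no subpolynomial upper bound for the ground state was known for $d=2$ or $d=3$.

\noindent In this paper we prove the three predictions for the ground state of the model with a field term of Villain form. For $d\ge3$ the strength of the field is arbitrary. For $d=2$ it is infinite, and we also find the constant.

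\noindent The starting point is that the ground state is a uniformly distributed point in the Voronoi cell of a lattice. Such cells were described in \cite{BHN}. They are zonotopes and can be tiled by parallelepipeds indexed by spanning trees \cite{She,BBY}. De Jong and Shokrieh \cite{JS} used a tiling of this kind to compute the second moment of the Voronoi cell of the lattice of integral flows, and our planar computation uses the same tiling. A relation between \emph{driven} charge density waves and loop-erased walks has been proposed in physics, see \cite{WF}. The covariance formula below, the cubic identity that allows us to estimate it, and the application to roughness appear to be new.

\noindent Section \ref{Model} introduces the model. Section \ref{Main} contains the results, and Section \ref{Examples} illustrates the covariance formula. In Section \ref{Aux} we prove the combinatorial identities and a random walk estimate. The main theorems are proved in Section \ref{Proofs}.

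\section{The random field XY model without vortices}\label{Model}

Let $d\ge2$, $0<\mu\le1/3$ and $\kappa\in(0,\infty]$, and let $\Lambda=(\Z/L\Z)^d$ with $L\ge1/\mu$. The spin at $x\in\Lambda$ has angle $2\pi\varphi_x$. Absence of vortices means that $\varphi$ is a real-valued function. The field at $x$ has direction $2\pi\omega_x$, where the $\omega_x$ are i.\,i.\,d.\ and uniform on $[0,1)$. The Hamiltonian is
\begin{equation}\label{Ham}
\mathcal H(\varphi)~=~\frac12\sum_{\{x,y\}:\,x\sim y}(\varphi_x-\varphi_y)^2+\frac{\mu^2}2\sum_x\varphi_x^2+\frac\kappa2\sum_x\dist(\varphi_x-\omega_x,\Z)^2 .
\end{equation}
The last term couples the spins to a field of strength $\kappa$, with the periodic parabola in place of the cosine. For $\kappa=\infty$ it is the constraint $\varphi_x\in\omega_x+\Z$, and one obtains the disordered substrate model. The second term plays the role of a boundary condition. The effective size of the system is $1/\mu$, and $\mu=1/L$ is allowed. From now on $\varphi$ is the minimizer of \eqref{Ham}. We shall see that it is a.\,s.\ unique and centered.

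\noindent We write $|x|$ for the maximum norm of a site and $|k|$ for the Euclidean norm of a wave vector $k\in\frac{2\pi}L\Z^d\cap(-\pi,\pi]^d$. We put $\hat a(k)=\sum_xa(x)e^{-ik\cdot x}$ and $\lambda(k)=\sum_i2(1-\cos k_i)$. The \emph{structure factor} is $S(k)=|\Lambda|^{-1}\E|\hat\varphi(k)|^2$. The constants $c,C$ and those implicit in $\lesssim$ and $\asymp$ depend only on $d$ and $\kappa$.

\noindent It is useful to work on general graphs. A \emph{network} is a finite connected multigraph without loops on $V\cup\{o\}$, with conductances $c_e>0$ and root $o$. The total conductance between $x$ and $y$ is $c(x,y)$. Functions on $V$ are extended by $a(o)=0$. Each edge has a fixed orientation, and $\nabla_ea=\langle b_e,a\rangle$ is the increment of $a$ along $e$. The Laplacian $Q$ is defined by $\langle a,Qa\rangle=\sum_ec_e(\nabla_ea)^2$, and $G=Q^{-1}$. For i.\,i.\,d.\ uniform $(\omega_x)_{x\in V}$, the \emph{ground state} $u$ of the network is the minimizer of $\langle u,Qu\rangle$ on $\omega+\Z^V$. We call $p=Qu$ the \emph{pinning force}.

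\noindent The model \eqref{Ham} is of this form. Let $A=-\Delta+\mu^2$ and write the last term of \eqref{Ham} as the minimum of $\frac\kappa2\|\varphi-u\|_2^2$ over $u\in\omega+\Z^\Lambda$. Minimizing first over $\varphi$ leaves $\frac12\langle u,Qu\rangle$ and gives
\begin{equation}\label{red}
Q=\kappa A(\kappa+A)^{-1},\qquad A\varphi=Qu=p .
\end{equation}
For $\kappa=\infty$ this means $Q=A$. Thus $Q$ is the Laplacian of a translation invariant network with $V=\Lambda$ and
\[
c(x,y)=\kappa^2(\kappa+A)^{-1}(x,y),\qquad c(x,o)=\nu^2:=\frac{\kappa\mu^2}{\kappa+\mu^2}.
\]
We call it the \emph{torus network}. Note that $\nu\le\mu\lesssim\nu$. The operator $Q_0=Q-\nu^2$ has symbol $\hat Q_0(k)\asymp|k|^2$, and $-Q_0$ generates a continuous-time random walk on $\Lambda$. This walk is the projection of a symmetric walk on $\Z^d$ whose variance per unit time is at most $C$ and whose nearest-neighbor rates are at least $c$.

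\noindent Finally, $T$ denotes the random spanning tree of a network, chosen with probability proportional to $\prod_{e\in T}c_e$. The \emph{median} $\med(x,y,z)$ is the unique vertex lying on all three paths of $T$ that join two of $x,y,z$. In particular $\med(x,y,y)=y$.

\section{Main results}\label{Main}

\begin{theorem}[Bragg glass]\label{T1}
Let $\kappa\in(0,\infty]$. The following holds uniformly in $\mu$ and $L$.
\begin{itemize}
\item[(i)] For $d\ge3$,
\[
\E\varphi_0^2~\asymp~\begin{cases}\log(1/\mu),&d=3,\\ \log\log(1/\mu),&d=4,\\ 1,&d\ge5.\end{cases}
\]
\item[(ii)] For $d=3$ and all $k$ and $x$,
\[
S(k)\asymp(|k|+\mu)^{-3},\qquad \E(\varphi_x-\varphi_0)^2\asymp\log\big(1+\min\{|x|,1/\mu\}\big).
\]
\end{itemize}
\end{theorem}

\begin{theorem}[Super-roughness]\label{T2}
Let $d=2$ and $\kappa=\infty$. As $\mu\to0$ with $L\ge1/\mu$, the variance $\E(\varphi_x-\varphi_0)^2$ converges to
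\[
\mathcal D(x)=2\int_{[-\pi,\pi]^2}(1-\cos k\cdot x)\frac{\Gamma_\infty(k)}{\lambda(k)^2}\frac{dk}{(2\pi)^2},
\]
where
\begin{equation}\label{Ginf}
\Gamma_\infty(k)=\frac{\lambda(k)}6+4\int_{[-\pi,\pi]^2}\frac{\big(\sin\frac{k_1}2\sin q_2-\sin\frac{k_2}2\sin q_1\big)^2}{\lambda(q-\frac k2)\,\lambda(q+\frac k2)}\frac{dq}{(2\pi)^2}.
\end{equation}
Moreover, as $|x|\to\infty$,
\[
\mathcal D(x)=\frac{\log^2|x|}{8\pi^2}+O(\log|x|).
\]
\end{theorem}

\noindent For the spin angle $2\pi\varphi$ the leading term is therefore $\frac12\log^2|x|$. Both theorems rest on the following formula.

\begin{theorem}[Covariance formula]\label{T3}
In every network, $p$ is uniformly distributed on a centrally symmetric convex polytope. For distinct $v,w\in V\cup\{o\}$ put
\begin{equation}\label{J}
J(v,w)=\frac1{12}\sum_{y,y'}c(v,y)\,c(v,y')\,\P\big(\med(v,y,y')=w\big).
\end{equation}
Then $J$ is symmetric, and for every $a\in\R^V$
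\begin{equation}\label{cov}
\Var\langle p,a\rangle=\sum_{\{v,w\}}J(v,w)\big(a(v)-a(w)\big)^2 .
\end{equation}
\end{theorem}

\noindent For the torus network, \eqref{red} and \eqref{cov} give
\begin{equation}\label{Gamma}
S(k)=\frac{\Gamma(k)}{(\lambda(k)+\mu^2)^2},\qquad\Gamma(k):=J(0,o)+\sum_{w\in\Lambda\setminus\{0\}}J(0,w)(1-\cos k\cdot w).
\end{equation}

\begin{remark}
By Theorem \ref{T3} and the Brunn-Minkowski inequality, every nonzero linear functional $Y$ of $\varphi$ has a symmetric log-concave law. If $\sigma^2$ is its variance, it follows that $\P(|Y|\le t\sigma)\le Ct$ and $\P(|Y|\ge t\sigma)\le2e^{-ct}$. So the theorems describe typical samples and not only second moments.
\end{remark}

\begin{remark}
We do not treat positive temperature, vortices or the cosine potential at finite strength. Nor do we prove the predicted power law for the spin correlation. For $d=2$ and $\kappa<\infty$ our proof gives only the upper bound $\E\varphi_0^2\lesssim\log^3(1/\mu)$.
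\end{remark}

\noindent The proofs have four steps.
\begin{enumerate}
\item A tiling of the Voronoi cell expresses $p$ through a spanning tree (Lemma \ref{tiling}).
\item Second moments of $p$ become sums over subgraphs shaped like the letter $\theta$. The sums along their three arms telescope, which gives Theorem \ref{T3}. Third moments of two-component forests lead to the same subgraphs (Lemma \ref{theta}).
\item This cubic identity bounds the tail of $J$ from both sides by intersection probabilities of two random walks (Lemmas \ref{cons} and \ref{inter}). For $d=3$ the tail beyond distance $r$ is of order $1/r$, which yields $\Gamma(k)\asymp|k|+\mu$.
\item For $d=2$, planar duality turns the variance into the second derivative of the logarithm of a determinant.
\end{enumerate}

\section{Examples}\label{Examples}

\begin{example}[The triangle]
Take the triangle on $\{v,w,o\}$ with unit conductances. In \eqref{J} the pair $(w,w)$ contributes $1$, and the pairs $(w,o)$ and $(o,w)$ contribute $1/3$ each. Hence $J\equiv5/36$ and $\E\langle u,Qu\rangle=5/18$. This is the classical second moment of the Voronoi hexagon of the triangular lattice with squared minimal distance $2$.
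\end{example}

\begin{example}[The total phase]
The counterpart of the total magnetization of the Curie-Weiss model is $\sum_x\varphi_x$. Let $\kappa=\infty$, and let $U_0$ be the component of $0$ in the forest obtained from $T$ by deleting $o$. Formula \eqref{zero} below and Wilson's algorithm give
\[
\E\Big(\sum_x\varphi_x\Big)^2=\frac{|\Lambda|}{12}\,\E|U_0|
\]
in every dimension. For $d=3$ and $\mu=1/L$ the mean phase therefore has fluctuations of order one, whereas perturbation theory would suggest $L^{1/2}$.
\end{example}

\section{Auxiliary results}\label{Aux}

Let $\tau=\det Q$. By the matrix-tree theorem, $\tau=\sum_T\prod_{e\in T}c_e$. For a set $F$ of edges put $\wt(F)=\tau^{-1}\prod_{e\in F}c_e$. For $e\notin T$ let $C_e$ be the cycle in $T+e$, oriented along $e$ and regarded as a unit flow. We use Wilson's algorithm and the standard monotonicity of $T$ under wiring, for which we refer to \cite{BLPS}. The first lemma is the tiling of \cite{She,BBY} in probabilistic form.

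\begin{lemma}\label{tiling}
Let $\xi$ be a vector indexed by the edges such that $\langle\xi,C\rangle\ne0$ for every cycle $C$. Given $T$, let $\sigma_e$, $e\in T$, be independent and uniform on $[-\frac12,\frac12]$. For $e\notin T$ let $\sigma_e=s_e/2$ with $s_e=\sgn\langle\xi,C_e\rangle$. Then $p$ has the law of $\sum_ec_e\sigma_eb_e$.
\end{lemma}

\begin{proof}
The Voronoi cell $\mathcal V$ of $\Z^V$ for the form $\langle\cdot,Q\cdot\rangle$ is a centrally symmetric convex polytope and a fundamental domain. Since $u$ is the representative of $\omega$ in $\mathcal V$, it is a.\,s.\ unique and uniform on $\mathcal V$. Hence $p$ is uniform on $Q\mathcal V$, which has volume $\tau$.

Suppose that $Qu=\sum_ec_e\sigma_eb_e$ with all $|\sigma_e|\le\frac12$. For $n\in\Z^V$,
\[
\langle u+n,Q(u+n)\rangle-\langle u,Qu\rangle=\sum_ec_e\big(2\sigma_e\nabla_en+(\nabla_en)^2\big)\ge0,
\]
so $u\in\mathcal V$. Thus $Q\mathcal V$ contains the parallelepiped $Z_T$ obtained by fixing $T$ and letting $(\sigma_e)_{e\in T}$ vary. Its volume is $\prod_{e\in T}c_e$, and these volumes add up to $\tau$. It remains to show that the $Z_T$ have disjoint interiors.

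Let $p$ be an interior point of $Z_T$, with flow $j_e=c_e\sigma_e$. Any other flow $j'$ with $\sum_ej'_eb_e=p$ and $|j'_e|\le c_e/2$ satisfies $j'-j=\sum_{e\notin T}(j'_e-j_e)C_e$. Each term $(j'_e-j_e)\langle\xi,C_e\rangle$ is nonpositive, and at least one is negative. So $j$ is the unique maximizer of $\langle\xi,\cdot\rangle$ among these flows. Hence $p$ determines $j$, and with it $T=\{e:|j_e|<c_e/2\}$.
\end{proof}

\noindent A \emph{theta subgraph} is a connected spanning subgraph $H$ that consists of three internally disjoint paths between two vertices $v_H\ne w_H$, together with pendant trees. We call the three paths the \emph{arms}. Let $z_H$ be the first vertex on the arms that is reached from $o$ in $H$, and put $\delta_Ha=a(v_H)-a(w_H)$.

\noindent A \emph{two-forest} is a spanning forest $F$ with two components. Let $U_F$ be the vertex set of the component not containing $o$, and put
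\[
\alpha_F(a)=\sum_{x\in U_F}(Qa)(x)=\sum_{x\in U_F,\ y\notin U_F}c(x,y)\big(a(x)-a(y)\big).
\]

\noindent To remove diagonal terms, we replace every edge $e$ by $N$ parallel edges of conductance $c_e/N$. This changes neither $Q$, $p$ and $J$ nor the sums over two-forests below. We write $\doteq$ for equality up to an error that vanishes as $N\to\infty$, the network being fixed.

\begin{lemma}\label{theta}
With sums over theta subgraphs $H$ and two-forests $F$, we have
\begin{gather}
\sum_{H:\,\{v_H,w_H\}=\{v,w\}}\wt(H)~\doteq~2J(v,w),\label{id1}\\
\Var\langle p,a\rangle~\doteq~\frac12\sum_H\wt(H)(\delta_Ha)^2,\label{id2}\\
\sum_F\wt(F)\prod_{i=1}^3\alpha_F(a_i)~\doteq~2\sum_H\wt(H)\sum_{i=1}^3\big(a_i(v_H)+a_i(w_H)-2a_i(z_H)\big)\prod_{j\ne i}\delta_Ha_j.\label{id3}
\end{gather}
\end{lemma}

\begin{proof}
ad \eqref{id1}: Choose an ordered pair $e=vy$, $f=vy'$ among the three arm edges at $v$. Deleting them from $H$ leaves a spanning tree in which $\med(v,y,y')=w$. Conversely, adding distinct edges $e,f\notin T$ at $v$ to a tree with this property gives a theta subgraph with branch points $v,w$. The left side of \eqref{id1} is therefore
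\[
\frac16\sum_{e\ne f}c_ec_f\,\P\big(e,f\notin T,\ \med(v,y,y')=w\big).
\]
The restrictions $e\ne f$ and $e,f\notin T$ change this sum by $O(1/N)$.

\noindent ad \eqref{id2}: We apply Lemma \ref{tiling} with i.\,i.\,d.\ standard Gaussians $\xi_e$ that are independent of $T$. Expand the square of $\langle p,a\rangle=\sum_ec_e\sigma_e\nabla_ea$. The diagonal terms sum to $O(1/N)$, and off-diagonal terms that involve a tree edge have mean zero. Hence
\[
\Var\langle p,a\rangle\doteq\frac14\sum_T\ \sum_{e,f\notin T,\ e\ne f}\wt(T+e+f)\,\E[s_es_f]\,\nabla_ea\,\nabla_fa .
\]
If $C_e$ and $C_f$ have no common edge, then $\E[s_es_f]=0$. Otherwise $H=T+e+f$ is a theta subgraph, and $e,f$ lie on different arms. Every such pair of edges of $H$ occurs.

Fix $H$ and orient its arms from $w_H$ to $v_H$. Let $\xi_1,\xi_2,\xi_3$ be the sums of $\xi$ along them. If $e$ lies on arm $i$, $f$ lies on arm $j$, and $l$ is the third arm, then $s_es_f=\sgn(\xi_i-\xi_l)\sgn(\xi_j-\xi_l)$. This does not depend on the positions of $e$ and $f$ on their arms, so summing over these positions gives the factor $(\delta_Ha)^2$. The product of signs is $-1$ if $\xi_l$ is the middle one of the three numbers, and $+1$ otherwise. Its sum over the six ordered pairs $(i,j)$ is thus $2$.

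\noindent ad \eqref{id3}: Expand the product into a sum over triples of edges leaving $U_F$. Triples with a repetition contribute $O(1/N)$. Adding three distinct such edges to $F$ gives a theta subgraph with one of them on each arm. Its branch points are the medians of their endpoints in the two components. Conversely, deleting one edge from each arm of $H$ gives a two-forest that separates $v_H$ from $w_H$.

Orient the arms as before, and choose an arm that contains $z_H$. Then $v_H\in U_F$ if and only if the edge deleted from this arm lies between $v_H$ and $z_H$. In that case the product of the three increments is counted with the sign $+$, and otherwise with the sign $-$. If $a_i$ is assigned to this arm, the sum along it is
\[
\big(a_i(v_H)-a_i(z_H)\big)-\big(a_i(z_H)-a_i(w_H)\big).
\]
The other two arms give the factors $\delta_Ha_j$, $j\ne i$, and they can be assigned in two ways.
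\end{proof}

\noindent For $B\subset V$ let $h_B(y)$ be the probability that the network walk from $y$ hits $B$ before $o$. The capacity
\[
\Cp(B)=\min\{\langle h,Qh\rangle:h=1\text{ on }B\}=\sum_yc(y,o)h_B(y)
\]
is monotone and subadditive. Let $\gamma_x$ be the path in $T$ from $x$ to $o$, without its endpoint $o$. It is the loop-erasure of the walk from $x$.

\begin{lemma}\label{cons}
In every network the following holds.
\begin{itemize}
\item[(i)] $\big|\sum_F\wt(F)\alpha_F(a)^3\big|\le48\,\|a\|_\infty\Var\langle p,a\rangle$.
\item[(ii)] $\sum_{v\in V}J(v,o)G(v,x)=\frac1{12}\E\Cp(\gamma_x)$ for all $x\in V$.
\item[(iii)] Let $v\in D\subset V$, and let $J_D$ belong to the network in which all vertices outside $D$ are identified with $o$. Then $\sum_{w\notin D}J(v,w)\le J_D(v,o)$, where the sum includes $w=o$.
\end{itemize}
\end{lemma}

\begin{proof}
ad (i): Take $a_1=a_2=a_3=a$ in \eqref{id3} and use \eqref{id2}.

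\noindent ad (ii): Take $a_1=a_2=\mathbf 1_V$ and $a_3=G(\cdot,x)$ in \eqref{id3}. A theta subgraph contributes only if $o$ is one of its branch points. Then $z_H=o$, and each of the three terms equals $G(v,x)$, where $v$ is the other branch point. By \eqref{id1} the right side tends to $12\sum_vJ(v,o)G(v,x)$.

The left side is $\sum_{F:\,x\in U_F}\wt(F)\beta(U_F)^2$, where $\beta(U)=\sum_{y\in U}c(y,o)$. Adding to $F$ an edge from $U_F$ to $o$ gives a spanning tree in which $U_F$ is the component $U_x$ of $x$ after deleting $o$. This is a bijection, so the left side equals $\E\beta(U_x)$. By Wilson's algorithm, $\P(y\in U_x\mid\gamma_x)=h_{\gamma_x}(y)$.

\noindent ad (iii): If $\med(v,y,y')\notin D$, then no two of $v,y,y'$ are joined by a path of $T$ that stays in $D$. This is a decreasing event for the edges inside $D$, so its probability does not decrease when the complement of $D$ is wired. In the wired network it is the event that the median is $o$. Now sum over $y,y'$ as in \eqref{J}.
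\end{proof}

\noindent The last lemma concerns the walk on $\Lambda$ generated by $-Q_0$. The arguments are classical. The one for the loop-erasure $\LE$ is due to Lyons, Peres and Schramm \cite{LPS}. Put
\[
\psi(r)=\begin{cases}r^{d-4},&d=2,3,\\ 1/\log(1+r),&d=4,\\ 1,&d\ge5.\end{cases}
\]

\begin{lemma}\label{inter}
Let $1\le\rho\le1/\nu$. Under $\P_z$, let $X$ and $Y$ be independent walks started at $0$ and $z$ and killed at rate $\rho^{-2}$. Let $X_*$ be the last position of $X$. There is a constant $M\ge1$ such that
\begin{align}
\sum_z\P_z(X\cap Y\ne\emptyset)&\lesssim\rho^4\psi(\rho),\label{up}\\
\sum_{|z|\le M\rho}\P_z\big(\LE(X)\cap Y\ne\emptyset,\ |X_*|\le M\rho\big)&\gtrsim\rho^4\psi(\rho).\label{low}
\end{align}
\end{lemma}

\begin{proof}
Let $g=(Q_0+\rho^{-2})^{-1}$, so that $\sum_xg(0,x)=\rho^2$. Since $\rho\lesssim L$,
\[
\mathcal B:=\sum_xg(0,x)^2=|\Lambda|^{-1}\sum_k\big(\hat Q_0(k)+\rho^{-2}\big)^{-2}\asymp1/\psi(\rho).
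\]
Let $I=\iint\mathbf 1\{X_s=Y_t\}\,ds\,dt$. The Markov property gives $\sum_z\E_zI=\rho^4$ and, with the four possible orders of the times, $\sum_z\E_zI^2=4\rho^4\mathcal B$.

On the event $\{X_s=Y_t\}$, the conditional expectation of $I$ given $X[0,s]$ and $Y[0,t]$ is at least $\mathcal B$. We apply Cairoli's inequality, that is, Doob's $L^2$ inequality in each of the two time parameters. It yields $\P_z(X\cap Y\ne\emptyset)\le16\,\E_zI^2/\mathcal B^2$, and \eqref{up} follows.

Call an intersection $X_s=Y_t$ \emph{good} if the earliest point of $\LE(X[0,s])$ that is visited by $Y[t,\infty)$ is not later than the earliest one visited by $X[s,\infty)$. In this case that point belongs to $\LE(X)\cap Y$. Given the two pasts, the two futures are i.\,i.\,d., so an intersection is good with conditional probability at least $1/2$.

Let $I'\le I$ be the integral over good intersections, multiplied by the indicator of $\{|z|\le M\rho,\ |X_*|\le M\rho\}$. Under the probability measure $\rho^{-4}\sum_z\E_z[I\,\cdot\,]$, each of $z$ and $X_*$ is a sum of two steps with law $\rho^{-2}g(0,\cdot)$. By Chebyshev's inequality, $\sum_z\E_zI'\ge\rho^4(\frac12-CM^{-2})\ge\rho^4/4$ for large $M$. The Cauchy-Schwarz inequality now gives $\sum_z\P_z(I'>0)\ge\rho^4/(64\mathcal B)$.
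\end{proof}

\section{Proofs}\label{Proofs}

\begin{proof}[Proof of Theorem \ref{T3}]
The first assertion was shown in the proof of Lemma \ref{tiling}. The other two follow from \eqref{id1} and \eqref{id2} by letting $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For the torus network put
\[
t(r)=J(0,o)+\sum_{|w|>r}J(0,w),\qquad W(r)=J(0,o)+\sum_{w\ne0}J(0,w)\min\{|w|^2/r^2,1\}.
\]
By \eqref{J} we have $t(0)\lesssim1$, and $J(0,w)\ge c(0,w)^2/12\gtrsim1$ for nearest neighbors $w$ of $0$. Hence \eqref{Gamma} gives, for all $r\ge1$,
\begin{equation}\label{triv}
|k|^2\lesssim\Gamma(k)\lesssim(1+r^2|k|^2)\,W(r).
\end{equation}
In particular $\E\varphi_0^2\gtrsim1$. Since $\sum_vG(v,0)=\nu^{-2}$, Lemma \ref{cons} (ii) gives
\begin{equation}\label{zero}
\Gamma(0)=J(0,o)=\frac{\nu^4}{12}\sum_z\E\,h_{\gamma_0}(z)\asymp\psi(1/\mu),
\end{equation}
where we used Lemma \ref{inter} with $\rho=1/\nu$.

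\medskip
\noindent\emph{Step 1: The tail of $J$.} We allow $d=2$ in this step and show that for $1\le r\le1/\mu$
\begin{equation}\label{tail}
t(r)\lesssim\psi(r)\quad(d\ge3),\qquad t(r)\lesssim r^{-2}\log(1+r)\quad(d=2).
\end{equation}
As $t$ is bounded and nonincreasing, it suffices to estimate $t(2r)$ for integers $1\le r\le c/\mu$, with $c$ small. Let $D$ be the slab $\{|x_1|\le r\}$. The subscript $D$ refers to the network wired outside $D$. By Lemma \ref{cons} (iii) and the symmetries of the torus,
\[
J_D(v,o)\ge J(0,o)+\sum_{|w_1|>2r}J(0,w)\ge t(2r)/d\qquad(v\in D).
\]
The sum $\sum_vG_D(v,0)$ is the expected time until the walk from $0$ leaves $D$ or is killed at rate $\nu^2$. By Doob's inequality it is at least $cr^2$. Lemma \ref{cons} (ii) therefore yields
\begin{equation}\label{tcap}
r^2\,t(2r)\lesssim\E\Cp_D(\mathcal R),
\end{equation}
where $\mathcal R$ is the range of the unkilled walk from $0$ before it leaves $D$.

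Put $s(x)=(r+1-|x_1|)_+$ and split $D$ into the layers $D_\rho=\{\rho\le s<2\rho\}$, where $\rho=1,2,4,\dots\le r+1$. Let $\Cp^{\rho}$ be the capacity for the operator $Q_0+\rho^{-2}$ on $\Lambda$. For $B\subset D_\rho$, multiply the minimizer $h$ for $\Cp^\rho(B)$ by $\min\{s/\rho,1\}$. The product is $1$ on $B$ and vanishes outside $D$. The factor is $1/\rho$-Lipschitz, the jumps have bounded variance, and $\nu\lesssim1/\rho$. So the energy of the product is at most $C\langle h,(Q_0+\rho^{-2})h\rangle$, and $\Cp_D(B)\lesssim\Cp^\rho(B)$.

Now cover $\mathcal R\cap D_\rho$ by pieces of the trajectory. A piece begins at the first visit to $D_\rho$ after the end of the previous piece, provided that the walk has not left $D$. It lasts for an independent exponential time of mean $\rho^2$. By \eqref{up}, its expected $\Cp^\rho$-capacity is at most $\rho^{-2}\cdot C\rho^4\psi(\rho)$.

During a piece, the displacement in the direction of the nearer face of $D$ lies in $[2\rho,C\rho]$ with probability bounded from below. Indeed, the walk is the sum of a simple random walk of rate $c$ and an independent symmetric walk, and the upper restriction follows from Chebyshev's inequality. Since $r\le cL$, the piece then ends outside $D$. Hence the expected number of pieces is bounded, and
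\[
\E\Cp_D(\mathcal R)\lesssim\sum_{\rho\le r+1}\rho^2\psi(\rho),
\]
the sum being over powers of two. This is of order $r^2\psi(r)$ for $d\ge3$ and of order $\log(1+r)$ for $d=2$. With \eqref{tcap} we obtain \eqref{tail}.

\medskip
\noindent\emph{Step 2: Upper bounds.} A dyadic decomposition gives $W(r)\lesssim r^{-2}t(0)+\sum_{\rho\le r}(\rho/r)^2t(\rho)$. We insert \eqref{tail} and use \eqref{triv} with $r=r_k:=\max\{1,(|k|+\mu)^{-1}\}$. This yields
\begin{equation}\label{Gup}
\Gamma(k)\lesssim\psi(r_k)\quad(d\ge3),\qquad\Gamma(k)\lesssim r_k^{-2}\log^2(1+r_k)\quad(d=2).
\end{equation}
For $d=3$ this is the upper bound for $S(k)$. At most $C(L/\rho)^d$ wave vectors have $r_k\in[\rho,2\rho)$. For $d\ge3$ we thus get
\[
\E\varphi_0^2=|\Lambda|^{-1}\sum_kS(k)\lesssim\sum_{j:\,2^j\le1/\mu}2^{j(4-d)}\psi(2^j).
\]
This proves the upper bounds in (i) and settles the case $d\ge5$.

\medskip
\noindent\emph{Step 3: A lower bound on each scale.} Let $d\in\{3,4\}$. For integers $1\le r\le1/(3\mu)$ let $f_r$ be the uniform probability distribution on $\{|x|\le r\}$, and put
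\[
m(r)=r^{d-2}\sum_F\wt(F)\,f_r(U_F)^3 .
\]
We claim that for $r$ larger than a constant $r_0$
\begin{equation}\label{m}
r^{4-d}\psi(r)\lesssim m(r)\lesssim1 .
\end{equation}

From $\hat Q_0(k)\asymp|k|^2$ we get $\|e^{-sQ_0}f_r\|_\infty\lesssim\min\{r^{-d},s^{-d/2}+L^{-d}\}$. Integrating against $e^{-\nu^2s}ds$ and using $1/\nu\lesssim L$ gives
\begin{equation}\label{Gf}
\|Gf_r\|_\infty\lesssim r^{2-d}.
\end{equation}
By the matrix-tree theorem, the two-forests with $x,y\in U_F$ have total weight $G(x,y)$. Hence $m(r)\le r^{d-2}\langle f_r,Gf_r\rangle\lesssim1$.

For the lower bound, let $\gamma$ be a self-avoiding path from $x$ to $y$ in $\Lambda$. The two-forests that contain $\gamma$ in the component $U_F$ have total weight
\[
\det\big(G|_{\gamma\times\gamma}\big)\prod_{vw\in\gamma}c(v,w)=\int_0^\infty e^{-\nu^2s}\,\P\big(\LE(X[0,s])=\gamma\big)\,ds,
\]
where $X$ is the unkilled walk from $x$. The left side comes from the matrix-tree theorem, and the equality is the usual formula for the law of a loop-erased walk \cite[Chapter 9]{LL}. Given $\gamma$, Wilson's algorithm shows that $z\in U_F$ with probability $h_\gamma(z)$. Now take $\rho=r/(2M)$, and restrict to $|x|\le r/2$ and $|y-x|,|z-x|\le M\rho$. Since $\nu\le1/\rho$, the bound \eqref{low} gives
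\[
\sum_F\wt(F)f_r(U_F)^3\gtrsim r^{-3d}\cdot r^d\cdot\rho^2\cdot\rho^4\psi(\rho).
\]
This proves \eqref{m}.

Let $K\ge2$ be an integer with $Kr\le1/(3\mu)$. We apply Lemma \ref{cons} (i) to $a=G(f_r-f_{Kr})$. Then $\alpha_F(a)=f_r(U_F)-f_{Kr}(U_F)$, and $\|a\|_\infty\lesssim r^{2-d}$ by \eqref{Gf}. For $x,y\ge0$ one has $(x-y)^3\ge x^3/4-y^3$. Therefore
\begin{equation}\label{V}
V(r):=\Var\langle u,f_r-f_{Kr}\rangle\ge c\Big(\frac{m(r)}4-K^{2-d}m(Kr)\Big),
\end{equation}
with $c$ independent of $K$.

\medskip
\noindent\emph{Step 4: Lower bounds.} Let $d=4$ and $K=4$. Put $r_j=4^jr_0$, and let $n$ be maximal with $r_n\le1/(3\mu)$. We may assume that $n$ is large. The bounds $|1-\hat f_r(k)|\lesssim r^2|k|^2$ and $|\hat f_r(k)|\lesssim1/(r|k|)$ show that $\sum_j|\hat f_{r_j}-\hat f_{r_{j+1}}|^2\lesssim1$. Also $|\hat u|\asymp|\hat\varphi|$ by \eqref{red}. Hence \eqref{V} and \eqref{m} give
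\[
\E\varphi_0^2\gtrsim\sum_{j<n}V(r_j)\gtrsim\frac3{16}\sum_{j<n}m(r_j)-\frac{m(r_n)}{16}\ge c\log n-C .
\]
This proves (i) for $d=4$.

Let $d=3$. By \eqref{m} and \eqref{V} we can fix $K$ such that $V(r)\gtrsim1$ for $r_0\le r\le c/\mu$. On the other hand, \eqref{triv} yields
\[
V(r)\lesssim\frac{W(r)}{|\Lambda|}\sum_{k\ne0}\frac{1+r^2|k|^2}{|k|^4}\,|\hat f_r(k)-\hat f_{Kr}(k)|^2\lesssim r\,W(r).
\]
Here we used $|\hat f_r-\hat f_{Kr}|\lesssim r^2|k|^2$ for $|k|\le1/r$, and Parseval's identity for the other $k$. Thus $W(r)\gtrsim1/r$.

Now let $C_1\mu\le|k|\le c_1$, with $C_1$ large and $c_1$ small, and put $R=1/(\sqrt3\,|k|)$. By \eqref{tail} we can choose $r\asymp R$, a small multiple of $R$, such that $t(R)\le W(r)/2$. Then
\[
\sum_{0<|w|\le R}J(0,w)|w|^2\ge r^2\big(W(r)-t(R)\big)\gtrsim R .
\]
For these $w$ we have $|k\cdot w|\le1$. Since $J(0,\cdot)$ is invariant under the symmetries of the cube,
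\[
\Gamma(k)\gtrsim\sum_{0<|w|\le R}J(0,w)(k\cdot w)^2\gtrsim|k|^2R\gtrsim|k| .
\]
For $|k|<C_1\mu$ we have $\Gamma(k)\ge\Gamma(0)\asymp\mu$ by \eqref{zero}, and for $|k|>c_1$ we use \eqref{triv}. Altogether $\Gamma(k)\asymp|k|+\mu$, that is, $S(k)\asymp(|k|+\mu)^{-3}$.

The remaining claims follow by summing $S(k)$ and $2(1-\cos k\cdot x)S(k)$ over dyadic shells. In the second sum, each shell with $|k|\ge C/\min\{|x|,1/\mu\}$ contributes an amount of order one, and all other $k$ together contribute $O(1)$. If $x\ne0$, the sum is moreover bounded from below, because $S\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Step 1: The limit.} We generate $\med(v,y,y')$ by Wilson's algorithm rooted at $v$. By recurrence of $\Z^2$, its law converges in total variation as $\mu\to0$. The limit is the same as for large boxes of $\Z^2$ with unit conductances, free boundary and the root in a corner. Let $J_\infty$ be the resulting limit of \eqref{J}. Then $\Gamma$ converges uniformly to
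\[
\tilde\Gamma(k)=\sum_{w\ne0}J_\infty(0,w)(1-\cos k\cdot w).
\]
By \eqref{Gup}, $(1-\cos k\cdot x)S(k)\lesssim|x|^2\log^2(2+1/|k|)$. So the Riemann sums for $\E(\varphi_x-\varphi_0)^2$ converge to the asserted integral, with $\tilde\Gamma$ in place of $\Gamma_\infty$. Moreover, for finitely supported $a$, the variance of $\langle p,a\rangle$ in the boxes tends to $\int|\hat a|^2\,\tilde\Gamma\,dk/(2\pi)^2$. We identify $\tilde\Gamma$ by computing this variance in a second way.

\medskip
\noindent\emph{Step 2: Duality.} In a box containing the support of $a$ well inside, we apply Lemma \ref{tiling} with $\xi_e=\int_ex_1\,dx_2$. Then $\langle\xi,C\rangle$ is the signed area enclosed by $C$, and
\begin{equation}\label{plan}
\Var\langle p,a\rangle=\frac1{12}\sum_e\P(e\in T)(\nabla_ea)^2+\frac14\E Y^2,\qquad Y=\sum_{e\notin T}s_e\nabla_ea .
\end{equation}
The edges dual to the complement of $T$ form a uniform spanning tree of the dual graph. Direct this tree towards the outer face, and let $\pi(x)$ be the successor of an inner face $x$. For adjacent faces $x,y$, let $\vartheta(x,y)$ be the value of $a$ at the left end minus its value at the right end of the edge crossed from $x$ to $y$. The matrix $\vartheta$ is antisymmetric and has vanishing row sums.

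The directed dual edge of $e\notin T$ leads from the inside of $C_e$ to the outside. Hence $Y=\sum_x\vartheta(x,\pi(x))$. By the directed matrix-tree theorem, $\E e^{sY}=\det\mathcal L_s/\det\mathcal L_0$, where $\mathcal L_s$ is the Laplacian on the inner faces with weights $e^{s\vartheta(x,y)}$. At $s=0$ its first derivative is $-\vartheta$, and its second derivative is the Laplacian with conductances $\vartheta^2$. Put $G_*=\mathcal L_0^{-1}$. Then $\E Y=-\tr(G_*\vartheta)=0$. The effective resistance of a dual edge is the probability that it lies in the dual tree, so
\[
\E Y^2=\sum_e\P(e\notin T)(\nabla_ea)^2-\tr(G_*\vartheta G_*\vartheta).
\]

Now let the box grow. Then $\P(e\in T)\to1/2$. Up to an additive constant, $G_*$ converges to minus the potential kernel of $\Z^2$, whose symbol is $1/\lambda$. The constant does not affect the trace, because $\vartheta$ has vanishing row and column sums.

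Place the faces at their centers. For $a(x)=e^{ik\cdot x}$, a direct computation shows that $\vartheta$ maps $e^{i(q-k/2)\cdot x}$ to
\[
4\Big(\sin\frac{k_1}2\sin q_2-\sin\frac{k_2}2\sin q_1\Big)e^{i(q+k/2)\cdot x}.
\]
Since $-\tr(G_*\vartheta G_*\vartheta)$ is the squared Hilbert-Schmidt norm of $G_*^{1/2}\vartheta G_*^{1/2}$, Parseval's identity shows that \eqref{plan} tends to $\int|\hat a|^2\,\Gamma_\infty\,dk/(2\pi)^2$. Here $\frac16=\frac1{24}+\frac18$. Both $\tilde\Gamma$ and $\Gamma_\infty$ are even and $a$ is arbitrary, so they agree almost everywhere.

\medskip
\noindent\emph{Step 3: Asymptotics.} Let $k$ be small. The bracket in \eqref{Ginf} vanishes at $q=\pm k/2$, and its gradient in $q$ is $O(|k|)$. The integrand is therefore bounded for $|q|\le2|k|$, and this region contributes $O(|k|^2)$. For $|q|>2|k|$ the integrand equals
\[
\frac{(k_1q_2-k_2q_1)^2}{4|q|^4}+O\Big(\frac{|k|^3}{|q|^3}+|k|^2\Big).
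\]
Integration in polar coordinates gives
\[
\Gamma_\infty(k)=\frac{|k|^2}{4\pi}\log\frac1{|k|}+O(|k|^2).
\]
In the integral for $\mathcal D(x)$, the error term and the region $|k|<1/|x|$ contribute $O(\log|x|)$. So does the cosine for $|k|\ge1/|x|$, since its angular average is $O((|k||x|)^{-1/2})$. We are left with
\[
\mathcal D(x)=\frac1{4\pi^2}\int_{1/|x|}^1\log\frac1s\,\frac{ds}s+O(\log|x|)=\frac{\log^2|x|}{8\pi^2}+O(\log|x|).\qedhere
\]
\end{proof}

\end{document}
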